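# Packing Steiner trees at edge-connectivity $(5/2+o(1))k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kriesell conjectured that a $2k$-edge-connected set of terminals in a graph is connected by $k$ edge-disjoint trees. The best known sufficient connectivity was $5k+4$. We prove that $(5/2+o(1))k$ suffices, with an error term independent of the graph. We also prove that the connectivity needed for $k$ edge-disjoint $T$-connectors is $(3+o(1))k$. Thus the conjecture of West and Wu, although false as stated, is asymptotically true.

## 1. Introduction

Graphs are finite and may have parallel edges. Let $T\subseteq V(G)$ be a set of at least two *terminals*. It is *$\lambda$-edge-connected* if every edge cut separating two terminals has at least $\lambda$ edges.

A *$T$-tree*, or Steiner tree, is a tree containing $T$. A *$T$-path* joins two terminals and has no internal terminal. A *$T$-connector* is a union of edge-disjoint $T$-paths such that replacing each path by an edge gives a connected graph on $T$.

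**Previous results.** Kriesell [10] conjectured that $2k$-edge-connectivity of $T$ guarantees $k$ edge-disjoint $T$-trees. For $T=V(G)$ this follows from the Tutte–Nash-Williams theorem, and the constant 2 is optimal. Lau [11] proved the first linear bound. West and Wu [17] improved it to $6.5k$, and DeVos, McDonald and Pivotto [6] to $5k+4$, which was the best bound known. When the non-terminals form an independent set, Frank, Király and Kriesell [7] obtained $3k$. Hastrich and Simonov [9] survey these results and give exact algorithms for structured graphs.

For connectors, the best bound was $6k+6$ [6]. West and Wu [17] conjectured that $3k$ suffices. Čada, Kabela, Kaiser and Vrána [5] disproved this for $k=1$ and for every even $k$.

**New results.**

**Theorem 1.** *For every $\gamma>0$ there is $k_0$ such that the following holds for all $k\ge k_0$. If $T$ is $(5/2+\gamma)k$-edge-connected in a graph $G$, then $G$ contains $k$ edge-disjoint $T$-trees.*

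**Theorem 2.** *For every $\gamma>0$ there is $k_0$ such that the following holds for all $k\ge k_0$. If $T$ is $(3+\gamma)k$-edge-connected in a graph $G$, then $G$ contains $k$ edge-disjoint $T$-connectors. The constant 3 is optimal.*

Theorem 1 also improves the constant in the special case treated in [7].

**Corollary 3.** *For $k\ge k_0(\gamma)$, every $(5/2+\gamma)k$-edge-connected hypergraph with hyperedges of size at most three has $k$ disjoint connected spanning subhypergraphs.*

To see this, apply Theorem 1 to the incidence graph and prune non-terminal leaves. A non-terminal of degree at most three then lies in at most one tree.

Kriesell's conjecture itself remains open. Our $k_0$ is large, and we do not claim an efficient algorithm.

**Outline.** We reduce the problem to spanning an auxiliary graph in each of $k$ colours, and represent its edges by vectors. We then colour small pieces of $G$ in a bounded number of rounds.

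Suppose that a fraction $\sigma$ of each direction is still unspanned, on average over the colours. A branching vertex can supply two new dimensions to one colour. By tracking $2\times2$ determinants, we show that this happens often enough to replace $\sigma$ by $(1-\eta)\sigma$ at a cost of about $\eta k(3\sigma-\sigma^2)$ in connectivity. The total cost is about
$$k\int_0^1(3-\sigma)\,d\sigma=\tfrac52k.$$
A quadratic consequence of the Kadison–Singer theorem (Lemma 5) lets us carry out each round with no loss depending on $|V(G)|$.

Several ingredients have precedents. Lau [11] used reductions along tight cuts. Maximum-entropy conductances appear in [2], and Kadison–Singer has been combined with effective resistances in work on thin trees [1, 8]. The rounds follow the pattern of Rödl's nibble and of the iterated random contraction of Steiner components in [4].

## 2. Rounding random matrices

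All random variables take finitely many values. We write $\preceq$ for the positive semidefinite (PSD) order and $\|\cdot\|$ for the operator norm. Projections are orthogonal. We use four known results.

**(A) Kadison–Singer with bounded traces.** If $Y_e$ are independent random PSD matrices with $\sum_e\mathbb EY_e\preceq\mu I$ and $\mathbb E\operatorname{tr}Y_e\le\delta$, then some outcome satisfies $\sum_eY_e\preceq(\sqrt\mu+\sqrt\delta)^2I$. The rank-one case is due to Marcus, Spielman and Srivastava [15], and the general case to Cohen and to Brändén. See [3, Theorem 2.1] for a proof.

**(B) Paving** [15]. For every $\xi>0$ there is $n(\xi)$ with the following property. The indices of any square matrix $M$ with zero diagonal can be partitioned into $n(\xi)$ classes whose principal submatrices have norm at most $\xi\|M\|$. (For non-Hermitian $M$, pave its Hermitian and skew-Hermitian parts and take a common refinement.)

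**(C) Mader's theorem** [14]. Suppose a vertex of a connected graph has degree 2 or at least 4, and meets no cut edge. Then some pair of its edges can be split off without changing the local edge-connectivities between other vertices.

**(D) Matroid union** [16, Chapter 42]. Given matroids on $J$ with rank functions $r_1,\dots,r_k$, the largest total size of disjoint sets, one independent in each matroid, is $\min_{J'\subseteq J}\big(|J\setminus J'|+\sum_ir_i(J')\big)$.

The first lemma combines (A) with bit-by-bit rounding, as in [12].

**Lemma 4.** *Let $Y_e$ be independent random PSD matrices with $\sum_e\mathbb EY_e\preceq\mu I$ and $\operatorname{tr}Y_e\le\delta$ always. Some outcome satisfies*
$$\Big\|\sum_e(Y_e-\mathbb EY_e)\Big\|\le10\sqrt{\mu\delta}+25\delta.$$

*Proof.* By approximation, assume all probabilities are dyadic. Suppose they are multiples of $2^{-j}$, where $j\ge1$, and that the current sum of means is at most $\mu_jI$.

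For each $e$, pair up the values whose probabilities are odd multiples of $2^{-j}$. For each pair $Y,Y'$, independently take $2^{1-j}(Y\oplus Y')$ or $2^{1-j}(Y'\oplus Y)$ with equal probability. These matrices have trace at most $2^{2-j}\delta$, and their means sum to at most $\mu_jI$. Add deterministic PSD matrices of small trace to make this sum exactly $\mu_jI$.

Every outcome has the form $(\mu_jI+\Delta)\oplus(\mu_jI-\Delta)$, where $\Delta=2^{-j}\sum\pm(Y-Y')$. By (A), some choice of signs gives $\|\Delta\|\le\mu_{j-1}-\mu_j$, where
$$\sqrt{\mu_{j-1}}=\sqrt{\mu_j}+2^{1-j/2}\sqrt\delta.$$
Move probability $2^{-j}$ within each pair according to these signs. The sum of means changes by $\Delta$, and all probabilities become multiples of $2^{1-j}$.

Repeat until the variables are deterministic. The total change has norm at most $(\sqrt\mu+5\sqrt\delta)^2-\mu$. ∎

A linear map $\Lambda$ between spaces of symmetric matrices is *positive* if it preserves PSD matrices. If also $\Lambda(I)\preceq I$, then $\|\Lambda(M)\|\le\|M\|$.

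**Lemma 5 (quadratic rounding).** *For every positive integer $R$ and every $0<\eta\le1/2$ there is $\delta>0$ with the following property. Let $X_e$ be independent random projections of rank at most $R$, and suppose $A=\sum_eX_e$ satisfies $\mathbb EA\preceq\eta I$. Let $\Lambda$ be positive, with $\Lambda(I)\preceq I$ and $\operatorname{tr}\Lambda(X)\le\delta\operatorname{tr}X$ for all PSD $X$. Then some outcome satisfies*
$$\|\Lambda(A-\mathbb EA)\|\le\eta^2,\qquad \Lambda(A^2-A)\preceq7\eta^2I.$$

*Proof. Step 1: short lists.* Take $\ell$ independent copies of each $X_e/\ell$ and apply Lemma 4. For a suitable $\ell=\ell(R,\eta)$, we obtain values $X_{e,1},\dots,X_{e,\ell}$ such that $M=\ell^{-1}\sum_{e,s}X_{e,s}$ is within $\eta^2/2$ of the original mean of $A$. In particular, $M\preceq2\eta I\preceq I$. From now on, choose each $X_e$ uniformly from its list.

*Step 2: paving.* Write each $X_{e,s}$ as a sum of $R$ matrices $vv^{\mathsf T}$, allowing $v=0$. Each $e$ now owns $m=\ell R$ vectors. The Gram matrix of all these vectors has norm at most $\ell$. Replace by zero all entries between vectors with the same owner, obtaining a matrix $G^\circ$ of norm at most $2\ell$.

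View $G^\circ$ as an $m\times m$ array of zero-diagonal matrices whose rows and columns are indexed by the owners. Pave each of them with $\xi=\eta/(2m\ell)$, and take a common refinement. We obtain classes $E_1,\dots,E_n$, with $n$ depending only on $R$ and $\eta$, on each of which $G^\circ$ has norm at most $\eta$.

Put $A_j=\sum_{e\in E_j}X_e$. In any outcome, write $A_j=VV^{\mathsf T}$, where the columns of $V$ are the chosen vectors. Then
$$A_j^2=\sum_{e\in E_j}X_e^2+VG'V^{\mathsf T}\preceq(1+\eta)A_j,$$
where $G'$ is the corresponding principal submatrix of $G^\circ$. Hence, in every outcome,
$$A^2\preceq(1+\eta)A+Q,\qquad\text{where } Q=\sum_{j\ne j'}A_jA_{j'}.\tag{1}$$
Moreover, $\mathbb EQ=M^2-\sum_j(\mathbb EA_j)^2\preceq4\eta^2I$.

*Step 3: one class at a time.* Fix the classes in order. When $E_j$ is fixed, the conditional expectations of $A$ and $Q$ change by $\Delta=A_j-\mathbb EA_j$ and by $\Delta B+B\Delta$, respectively. Here
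$$B=\sum_{j'<j}A_{j'}+\sum_{j'>j}\mathbb EA_{j'}$$
is already determined, and $\|B\|\le\ell$. We have
$$2(\Delta B+B\Delta)=(I+B)\Delta(I+B)-(I-B)\Delta(I-B).$$
Apply Lemma 4 to the matrices
$$\Lambda(X_e)\oplus\Lambda\big((I+B)X_e(I+B)\big)\oplus\Lambda\big((I-B)X_e(I-B)\big),\qquad e\in E_j.$$
Their means sum to at most $(1+\ell)^2I$, and their traces are at most $3\delta R(1+\ell)^2$. For small enough $\delta$, we can therefore fix $E_j$ so that both changes, after applying $\Lambda$, have norm at most $\eta^2/(2n)$.

In the end, $\|\Lambda(A-M)\|\le\eta^2/2$ and $\Lambda(Q)\preceq\frac92\eta^2I$. This gives the first conclusion, and hence $\Lambda(A)\preceq2\eta I$. The second now follows from (1). ∎

## 3. The graph of turns

Let $T$ be $\lambda$-edge-connected, where $\lambda\ge2$ is an integer. Write $\partial X$ for the set of edges with exactly one end in $X$, and $d(X)=|\partial X|$.

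### Normalisation

Attach a new vertex to each terminal by $\lambda$ parallel edges, and make the new vertices the terminals instead. Then delete edges, split off pairs of edges at non-terminals, and delete isolated vertices, for as long as $T$ stays $\lambda$-edge-connected.

Edges of the resulting graph correspond to edge-disjoint trails. Packings of trees therefore lift to the original graph. So do packings of connectors, after cutting the lifted paths at any internal terminals.

We may thus work in the resulting graph. It is connected and has no loops or cut edges. Terminals have degree $\lambda$, and non-terminals have degree 3 by (C).

Fix a terminal $t_0$. Call $X\subseteq V(G)-t_0$ *tight* if it contains a terminal and $d(X)=\lambda$. Since no edge can be deleted, every edge lies in $\partial X$ for some tight $X$.

**Claim.** *Tight sets $X\subseteq Y$ with the same terminals are equal.*

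Take $\lambda$ edge-disjoint paths from a terminal in $X$ to $t_0$. Each crosses $\partial X$ and $\partial Y$ exactly once, and together they use all edges of both cuts. A vertex in $Y\setminus X$ has degree 3, so it meets an unused edge $e$, which lies inside $Y\setminus X$.

Now take $\lambda$ edge-disjoint paths between any terminal in $X$ and any terminal outside $Y$. Their initial and final segments can be rejoined through the middle segments of the first family, avoiding $e$. Thus $e$ could be deleted, a contradiction. This proves the claim.

### Clusters

Suppose tight sets $X,Y$ *cross*, meaning that they intersect and neither contains the other. If $X\cap Y$ contained no terminal, then
$$d(X\setminus Y)+d(Y\setminus X)\le d(X)+d(Y)$$
would make $X\setminus Y$ tight, contrary to the claim. So they share a terminal. By submodularity, $X\cap Y$ and $X\cup Y$ are tight, and no edge joins $X\setminus Y$ to $Y\setminus X$. Consequently,
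$$\partial Y\subseteq\partial(X\cap Y)\cup\partial(X\cup Y).$$

Let $\mathcal L$ be a maximal laminar family of tight sets. Every edge $e$ lies in the cut of a member of $\mathcal L$. Indeed, choose a tight $Y$ with $e\in\partial Y$ that crosses the fewest members. If it crossed $X\in\mathcal L$, then both $X\cap Y$ and $X\cup Y$ would cross fewer, and one of their cuts would contain $e$.

The *clusters* are the members of $\mathcal L$, together with $\{t_0\}$ and $V(G)$. They form a rooted tree under inclusion, whose leaves are the single terminals.

For a non-leaf cluster $X$, let $N_X$ be the set of its vertices that lie in none of its children. These are non-terminals, and they have the following properties.

- No edge joins two vertices of $N_X$, since it would lie in no cut of $\mathcal L$.
- A vertex $s\in N_X$ has at most one edge leaving $X$, since otherwise $d(X-s)<\lambda$.
- It has at most one edge into each child $Y$, since otherwise $d(Y+s)<\lambda$.

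Subdivide each edge joining two different children of $X$. Add the new vertex to $X$ and its ancestors, so that it belongs to $N_X$. Do this for every $X$.

Call the vertices of all the sets $N_X$ *nodes*. The *legs* of $s\in N_X$ are its edges into children of $X$, directed away from $s$. Every edge is now a leg of exactly one node, and each node has at most one incoming edge. The nodes therefore form a rooted forest.

A *turn* is a pair of legs of one node. There are three kinds of node, and we weight their turns as follows.

| Node | Incoming edges | Legs | Turns | Weight $w_a$ of each turn |
|---|---|---|---|---|
| 2-root | 0 | 2 | 1 | 2 |
| 3-root | 0 | 3 | 3 | 1 |
| inner node | 1 | 2 | 1 | 1 |

Let $H_X$ be the graph on the children of $X$ in which each turn at a node of $N_X$ joins the two children entered by its legs. Let $H$ be the disjoint union of these graphs. Write $E$ for its edge set and $r$ for its graphic rank function. A set $F\subseteq E$ *spans* if $r(F)=r(E)$.

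A *route* of a turn is a $T$-path obtained by continuing both legs along directed edges until they reach terminals.

**Lemma 6.**

1. *Each $H_X$ is connected, and $w(E\setminus F)\ge\lambda(r(E)-r(F))$ for all $F\subseteq E$.*
2. *We have $r(F)\ge|F|/(2\lambda)$ for all $F\subseteq E$.*
3. *Distinct nodes in one tree of the forest have their turns in distinct components of $H$.*
4. *If $F$ spans and we choose a route for each of its turns, then joining the two ends of each route gives a connected graph on $T$.*

*Proof.* For part 1, partition the children of $X$ into $p\ge2$ parts. For each part, let $Z$ consist of its clusters together with the nodes of $N_X$ having at least two legs into them. Checking the three kinds of node gives
$$p\lambda\le\sum_Zd(Z)=w(\text{turns of }H_X\text{ between different parts})+d(X).$$
For example, an inner node with legs into different parts contributes 2 to the sum: one for its turn and one for its edge in $\partial X$. Since $d(X)\le\lambda$, the turns between parts have weight at least $\lambda(p-1)$. This proves part 1.

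At most $\lambda$ legs enter a cluster, and each leg lies in at most two turns. Thus $H$ has maximum degree at most $2\lambda$. A component of $F$ with $v\ge2$ vertices has at most $\lambda v\le2\lambda(v-1)$ edges, proving part 2.

The legs of a node enter disjoint child clusters, and directed paths never leave a cluster. This proves part 3. It also shows that a route of a turn joining $Y$ and $Y'$ has one end in each of them. Part 4 follows by induction up the cluster tree. ∎

A set of edges of $G$ is *closed* if, whenever it contains the incoming edge of a node, it also contains a leg of that node. A closed set contains a route of each turn it contains. By Lemma 6(4), **a closed set containing a spanning set of turns contains a $T$-tree**.

## 4. Turns as vectors

For $y\in\mathbb R^E$, define
$$\Phi(y)=\log\sum_Fe^{-y(F)}+\sum_{a\in E}\max\Big\{\frac{w_ay_a}{\lambda-1},\frac{y_a}{3\lambda}\Big\},$$
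where $F$ ranges over the maximal forests of $H$. Write $y^+$ and $y^-$ for the positive and negative parts of $y$. The greedy algorithm and Lemma 6 give
$$\begin{aligned}\min_Fy(F)&=\int_0^\infty\big(r(E)-r(\{a:y_a\le t\})\big)\,dt-\int_{-\infty}^0r(\{a:y_a\le t\})\,dt\\&\le\sum_a\Big(\frac{w_ay_a^+}{\lambda}-\frac{y_a^-}{2\lambda}\Big).\end{aligned}$$
Hence $\Phi(y)\to\infty$ as $\|y\|\to\infty$. Fix a minimiser $y$, and choose a random maximal forest with probability proportional to $e^{-y(F)}$. The optimality condition says that the probability $m_a$ of containing $a$ satisfies
$$\frac1{3\lambda}\le m_a\le\frac{w_a}{\lambda-1}.$$

Give $a$ conductance $e^{-y_a}$. Let $L_H$ be the resulting Laplacian, $W$ its range, and $L_H^{\dagger}$ its pseudoinverse. Place each vertex $x$ of $H$ at the point $v_x=(L_H^{\dagger})^{1/2}e_x\in W$. For a turn $a=xx'$, let $u_a$ be the unit vector in the direction $v_x-v_{x'}$, and put $U_a=u_au_a^{\mathsf T}$.

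By Kirchhoff's formula, $m_a$ is conductance times effective resistance. (See [13] for the standard electrical facts used here.) Thus $\sum_am_aU_a=I$ on $W$, and
$$\sum_aw_aU_a\succeq(\lambda-1)I,\qquad\sum_aU_a\preceq3\lambda I.\tag{2}$$

For $F\subseteq E$, let $P(F)$ be the projection of $W$ onto $\{u_a:a\in F\}^\perp$. The set $F$ spans exactly when $P(F)=0$. Different components of $H$ give orthogonal subspaces of $W$, and $P(F)$ preserves each of them.

For $x,x'$ in one component, $\|P(F)(v_x-v_{x'})\|^2$ is their effective resistance in $H/F$. Effective resistance satisfies the triangle inequality. Therefore, any three points $P(F)v_x$ from one component form a triangle with no obtuse angle.

For a plane $f\subseteq W$, let $\Pi_f$ be the projection onto $f$. Write $M|f$ for $\Pi_fM\Pi_f$, regarded as an operator on $f$.

**Lemma 7.** *Let $a_1,a_2,a_3$ be the turns of a 3-root, and let $f$ be the plane spanned by their vectors. Let $P=P(F)$, let $q=\det(P|f)$, and let $\Pi$ be the projection onto $Pf$. There are $\theta_1,\theta_2,\theta_3\in[0,1]$ such that*
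$$q\Pi=\sum_j\theta_jPU_{a_j}P.$$
*With $p_j=\|Pu_{a_j}\|^2$, we have $\sum_j\theta_jp_j=2q$ and $\theta_jp_j\le q$. Moreover, $\Pi_f\preceq\sum_jU_{a_j}$.*

*Proof.* If $q=0$, take all $\theta_j=0$. Otherwise, let $s_j$ be the side vector of the original triangle corresponding to $a_j$, and let $s_j'=Ps_j$. Let $\Delta$ and $\Delta'$ be the Gram determinants of two sides before and after projection. Then $q=\Delta'/\Delta$.

Let $g_j\ge0$ be the inner product of the two projected sides leaving the vertex opposite $s_j'$. If $x,x'$ are the projected sides leaving one vertex, expansion gives
$$\sum_jg_js_j's_j'^{\mathsf T}=\|x'\|^2xx^{\mathsf T}+\|x\|^2x'x'^{\mathsf T}-\langle x,x'\rangle(xx'^{\mathsf T}+x'x^{\mathsf T})=\Delta'\Pi.$$
So the required identity holds with $\theta_j=g_j\|s_j\|^2/\Delta$.

Each summand is at most $\Delta'\Pi$, so $g_j\le\Delta'/\|s_j'\|^2$. The right side is a squared altitude of the projected triangle. Projection does not increase altitudes, so $g_j\le\Delta/\|s_j\|^2$, and $\theta_j\le1$.

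Taking traces and norms gives the assertions about $p_j$. Taking $P=I$ gives the last assertion. ∎

## 5. Bounded patches and completion

We next cut the forest of nodes into subtrees of bounded size, called *patches*. For a patch $K$, put
$$B_K=\frac1\lambda\sum_{a\text{ a turn of }K}w_aU_a.$$

A partial colouring of the legs of $K$ is *valid* if each coloured leg entering a node of $K$ is continued by a leg of the same colour at that node. A turn *has colour $i$* if both its legs do.

**Lemma 8.** *For every $\varepsilon>0$ there is $R$ such that, for all $\lambda\ge\lambda_0(\varepsilon)$, there are disjoint patches, each with at most $R$ turns, satisfying*
$$(1-\varepsilon)I\preceq\sum_KB_K\preceq6I.\tag{3}$$
*Any valid colourings of the patches extend together to a partial edge-colouring of $G$ with closed colour classes.*

*Proof.* Let $L=\lceil12/\varepsilon\rceil$, and give roots depth zero. A *band* is a component of the subforest induced by the depths $mL+1,\dots,(m+1)L$, for some integer $m\ge0$.

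Each band independently chooses one of these $L$ depths uniformly. Its nodes at that depth are *cut nodes*. From each cut node, it then follows uniformly random legs for $2L$ steps, stopping early if it reaches a terminal.

An inner node lies on a path started by its ancestor at distance $j\ge0$ with probability at most $2^{-j}/L$. For each band, sum $U_a/\lambda$ over the turns of the nodes on its paths. These random matrices are independent and have trace at most $2^L(2L+1)/\lambda$. By (2), their means sum to at most $(6/L)I$. For large $\lambda$, Lemma 4 gives an outcome whose sum is at most $(\varepsilon-1/\lambda)I$. Fix that outcome.

Every directed path of $2L$ inner nodes contains a cut node. Thus each chosen path reaches another cut node or a terminal. Truncate it at the first such vertex. *Sacrifice* the nodes preceding that vertex, and call their legs on the path *designated*.

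A sacrificed node belongs only to the path of its nearest cut ancestor, counting itself. It therefore has exactly one designated leg, which enters a sacrificed node or a terminal.

The patches are the components left after removing the sacrificed nodes. Their directed paths have at most $2L$ nodes, so $R=4^{L+1}$ suffices. The bounds (3) follow from (2) and the choice of outcome.

To extend the colourings, work downwards and give each designated leg the colour, if any, of its node's incoming edge. Leave the other legs of sacrificed nodes uncoloured. No designated leg enters a patch, so all colour classes are closed. ∎

Call a set of turns in patches *separable* if every assignment of colours to these turns can be realised by valid colourings of their patches.

**Lemma 9 (completion).** *Let $\mathcal K$ be a set of patches with $\sum_{K\in\mathcal K}B_K\succeq\rho I$. Suppose $F_1,\dots,F_k\subseteq E$ satisfy*
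$$\sum_iP(F_i)\preceq\Big(\frac{\rho\lambda}3-10\sqrt{2\lambda R}-25R\Big)I.$$
*Then there are disjoint sets $J_1,\dots,J_k$ of turns in $\mathcal K$, with separable union, such that every $F_i\cup J_i$ spans.*

*Proof.* Independently in each patch, select turns and mark legs from the top down.

- At a 3-root, select a uniformly random turn.
- At a 2-root, select its turn with probability $2/3$.
- At an inner node with unmarked incoming edge, select its turn.
- At an inner node with marked incoming edge, mark one uniformly random leg.

Whenever a turn is selected, mark both its legs. If the top node of the patch is inner, pretend that its incoming edge is marked with probability $2/3$.

By induction, each leg is marked with probability $2/3$, and each turn $a$ is selected with probability $w_a/3$. The selected set $J$ is separable, because marked legs continue its turns along edge-disjoint paths.

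The mean of $\sum_{a\in J}U_a$ is $(\lambda/3)\sum_{K\in\mathcal K}B_K\preceq2\lambda I$. Write $P_i=P(F_i)$. By Lemma 4, some outcome satisfies $\sum_{a\in J}U_a\succeq\sum_iP_i$.

Consider the matroid on $J$ represented by the vectors $P_iu_a$, with rank function $r_i$. For $J'\subseteq J$, put $Q=P(J')$. Then
$$\begin{aligned}\sum_i\big(\operatorname{rank}P_i-r_i(J')\big)&=\sum_i\dim(\operatorname{im}P_i\cap\operatorname{im}Q)\le\sum_i\operatorname{tr}(P_iQ)\\&\le\sum_{a\in J}\|Qu_a\|^2\le|J\setminus J'|.\end{aligned}$$
By (D), there are disjoint independent sets $J_i$ of sizes $\operatorname{rank}P_i$, as required. ∎

**Proof of Theorem 2.** Put $\lambda=\lceil(3+\gamma)k\rceil$, and choose $\varepsilon>0$ with $(1-\varepsilon)(3+\gamma)>3$. For large $k$, Lemma 9 applies to the set of all patches, with every $F_i$ empty.

Give each turn of $\bigcup_iJ_i$ its own colour. Separability and Lemma 8 give edge-disjoint routes for all these turns. By Lemma 6(4), the routes of each $J_i$ form a connector.

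The matching lower bound is known [17], and we recall a short argument. Take $n$ terminals and, for each triple of them, $m$ non-terminals adjacent to that triple. The connectivity is $\lambda=m\binom{n-1}2$. Edge-disjoint $T$-paths use distinct non-terminals, so $k$ connectors require
$$k(n-1)\le m\binom n3=\frac{\lambda n}3.$$
Taking $n$ large shows that no constant below 3 suffices. ∎

## 6. Colouring one patch

We assign *test planes* to each patch $K$.

- If $K$ contains a 3-root, the plane spanned by the vectors of its turns is a test plane.
- Let $x$ be an inner node of $K$ whose parent is in $K$, and let $b$ be its turn. Fix a turn $a$ of the parent that contains the incoming edge of $x$. Then $\operatorname{span}(u_a,u_b)$ is a test plane.

Each patch has at most $R$ test planes. In the second case, $u_a\perp u_b$ by Lemma 6(3). Each turn is used to define at most three test planes, so Lemma 7 and (2) give
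$$\sum_f\Pi_f\preceq3\sum_aU_a\preceq9\lambda I.\tag{4}$$

Given sets $F_1,\dots,F_k\subseteq E$, write
$$P_i=P(F_i),\qquad S_i=I-P_i,\qquad h_f=\frac1k\sum_i\det(S_i|f).$$
A bar denotes an average over $i\in\{1,\dots,k\}$.

**Lemma 10.** *Let $0<\alpha\le\beta$ and $c=\alpha+\beta$. Suppose $\bar P\preceq\alpha I$, and $h_f\ge1-\beta$ for every test plane $f$ of $K$. Then there is a random valid colouring of $K$ with colours $1,\dots,k$ such that the projection $X_{K,i}$ onto*
$$\operatorname{span}\{P_iu_a:a\text{ is a turn of }K\text{ with colour }i\}$$
*satisfies*
$$\mathbb EX_{K,i}=\frac{\lambda}{kc}P_iB_KP_i.\tag{5}$$

*Proof.* Put $p_{a,i}=\|P_iu_a\|^2$, so $\bar p_a\le\alpha$. By Lemma 6(3), $X_{K,i}$ is the sum of the corresponding projections for the individual nodes. It suffices to give each node the expected contribution $(kc)^{-1}\sum_aw_aP_iU_aP_i$, summed over its turns.

We colour from the top down. For each processed turn $a$ and each leg $e\in a$, we maintain
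$$\Pr(e\text{ has colour }i)\ge\frac{p_{a,i}}{kc},\qquad\Pr(e\text{ is uncoloured})\ge\frac{\min\{\alpha,\beta-\bar p_a\}}c.\tag{6}$$

*A 2-root with turn $a$.* Give both legs colour $i$ with probability $2p_{a,i}/(kc)$, and otherwise leave them uncoloured. These probabilities sum to at most $(\bar p_a+\alpha)/c\le1$. The contribution is correct, and (6) holds.

*A 3-root with plane $f$.* Apply Lemma 7 to each $P_i$, obtaining $q_i$, $\theta_{j,i}$ and $p_{j,i}$. Choose among the following mutually exclusive outcomes:

- Give all three legs colour $i$, with probability $q_i/(kc)$.
- Give only the two legs of $a_j$ colour $i$, with probability $(1-\theta_{j,i})p_{j,i}/(kc)$.

With the remaining probability, colour nothing. By Lemma 7, the expected contribution is correct.

We check that these probabilities sum to at most one. The matrix $M=\sum_jU_{a_j}-\Pi_f$ is PSD and has trace 1. Since $q_i=\operatorname{tr}(P_i\Pi_f)-1+\det(S_i|f)$, we have
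$$q_i+\sum_j(1-\theta_{j,i})p_{j,i}=\sum_jp_{j,i}-q_i=\operatorname{tr}(P_iM)+1-\det(S_i|f).$$
The average over $i$ is at most $\alpha+\beta=c$, as needed.

For the leg shared by $a_1$ and $a_2$, the probability of colour $i$, multiplied by $kc$, is
$$q_i+(1-\theta_{1,i})p_{1,i}+(1-\theta_{2,i})p_{2,i}.$$
By Lemma 7, this lies between $p_{1,i}$ and $p_{1,i}+p_{2,i}$. So the leg is coloured with probability at most $(\bar p_{a_1}+\alpha)/c$. By symmetry, (6) holds for all three turns.

*An inner node $x$ with turn $b$.* To *activate* $x$ in colour $i$ means to give both legs that colour. We will activate it in colour $i$ with probability exactly $p_{b,i}/(kc)$, which gives the correct contribution. If $x$ is not activated, pass the colour of its incoming edge, if any, to one uniformly random leg.

If $x$ is the top node of $K$, its incoming edge is uncoloured, and we use these activation probabilities directly.

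Otherwise, let $e$ be its incoming edge and $f=\operatorname{span}(u_a,u_b)$ its test plane. Choose conditional activation probabilities so that
$$\begin{aligned}\Pr(e\text{ has colour }i\text{ and }x\text{ is activated in }i)&=\frac{\min\{p_{a,i},p_{b,i}\}}{kc},\\\Pr(e\text{ is uncoloured and }x\text{ is activated in }i)&=\frac{(p_{b,i}-p_{a,i})^+}{kc},\end{aligned}$$
and make no other activations.

The first requirement is feasible by (6). For the second, let $\nu$ be the average of $(p_{b,i}-p_{a,i})^+$. Clearly $\nu\le\alpha$. The turns $a,b$ lie in different components of $H$, so $\det(S_i|f)=(1-p_{a,i})(1-p_{b,i})$. Therefore
$$\bar p_a+\nu=\frac1k\sum_i\max\{p_{a,i},p_{b,i}\}\le1-h_f\le\beta.$$
By (6), the edge $e$ is uncoloured with probability at least $\nu/c$. So the second requirement is feasible too.

Finally, each leg of $x$ has colour $i$ with probability at least $p_{b,i}/(kc)$. It is uncoloured with probability at least
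$$\frac12\Big(1-\frac{\bar p_b}c\Big)=\frac{\alpha+(\beta-\bar p_b)}{2c}.$$
This maintains (6). ∎

## 7. Proof of Theorem 1

### Parameters

Choose $0<\varepsilon\le1/20$ so small that
$$(1+4\varepsilon)\Big(\frac52+2\varepsilon\big(1+\ln(1/\varepsilon)\big)\Big)+8\varepsilon\le\frac52+\gamma.\tag{7}$$
Take $R$ from Lemma 8, and set
$$C_1=648,\qquad C_2=2(2C_1+1)+42^2,\qquad C_3=28RC_1+7RC_2.$$
Choose $0<\eta\le10^{-3}$ such that $C_1\eta\le\varepsilon$ and $C_3\eta(1+\ln(1/\varepsilon))\le\varepsilon^3$. Let $N=\lceil\eta^{-1}\ln(1/\varepsilon)\rceil$.

Finally, let $k$ be sufficiently large in terms of these constants. Put $\lambda=\lceil(5/2+\gamma)k\rceil$, and construct the vectors and patches as above.

Define
$$\sigma_t=(1-\eta)^t,\qquad\tau_t=1-\sigma_t,\qquad\alpha_t=\sigma_t+\varepsilon,\qquad\beta_t=1-\tau_t^2+\varepsilon.$$
Then $\alpha_t\le\beta_t$, and their sum is $c_t=3\sigma_t-\sigma_t^2+2\varepsilon$. Put
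$$\pi_t=(1+4\varepsilon)\eta c_t\frac k\lambda\quad(0\le t<N),\qquad\pi_N=8\varepsilon\frac k\lambda.$$
We have
$$\eta\sum_{t\ge0}(3\sigma_t-\sigma_t^2)=3-\frac1{2-\eta}\le\frac52,$$
so (7) gives $\sum_{t=0}^N\pi_t\le1$. Also, $\pi_*=\min_t\pi_t$ has a positive lower bound independent of $k$.

### Batches

Independently assign each patch to batch $t$ with probability $\pi_t$, and discard it with the remaining probability. Represent an assignment of $K$ to batch $t$ by the matrix $B_K/\pi_t$ in block $t$ of a direct sum.

These matrices have trace at most $2R/(\lambda\pi_*)$. By Lemma 4 and (3), there are disjoint batches $\mathcal K_0,\dots,\mathcal K_N$ with
$$(1-2\varepsilon)\pi_tI\preceq\sum_{K\in\mathcal K_t}B_K\preceq7\pi_tI.\tag{8}$$
Round $t<N$ will colour patches of $\mathcal K_t$. The last batch is reserved for completion.

### The invariants

At time $t$, let $F_i$ be the set of turns given colour $i$ in earlier rounds. Define $P_i,S_i,h_f$ as in Section 6, and put $z_f=(\tau_t^2-h_f)^+\in[0,1]$. We maintain
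$$\bar P\preceq(\sigma_t+C_1\eta)I\tag{9}$$
and, for every $0\le s<N$,
$$Z_s:=\frac1{\pi_s}\sum_{K\in\mathcal K_s}\ \sum_{f\text{ of }K}z_f^2B_K\preceq C_3t\eta^2I.\tag{10}$$
Both hold at time zero. Assume they hold at time $t<N$.

### Choosing the colouring in round $t$

Call $K\in\mathcal K_t$ *good* if $z_f\le\varepsilon$ for all its test planes. By (10), $Z_t\preceq\varepsilon^3I$. The matrices $B_K$ of the other patches in this batch therefore sum to at most $\varepsilon\pi_tI$. By (8), the matrix
$$D=\frac\lambda{kc_t}\sum_{K\text{ good}}B_K$$
satisfies $\eta I\preceq D\preceq9\eta I$.

Lemma 10 applies to every good patch, with parameters $\alpha_t,\beta_t$. Colour the good patches independently in this way. On $W^{\oplus k}$, put
$$X_K=\bigoplus_iX_{K,i},\qquad A=\sum_KX_K=\bigoplus_iA_i.$$
Each $X_K$ is a projection of rank at most $R$. By (5),
$$\eta P_i\preceq\mathbb EA_i=P_iDP_i\preceq9\eta I.\tag{11}$$

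We now define the map to be used in Lemma 5. Let $M_{f,i}$ be the adjugate of the $2\times2$ matrix $S_i|f$, extended by zero on $f^\perp$. Then $0\preceq M_{f,i}\preceq\Pi_f$. For a symmetric matrix $X$ on $W^{\oplus k}$ with diagonal blocks $X_i$, set
$$\phi_f(X)=\frac1k\sum_i\operatorname{tr}(M_{f,i}X_i),\qquad\Lambda_s(X)=\frac1{14R\pi_s}\sum_{K\in\mathcal K_s}\ \sum_{f\text{ of }K}z_f\,\phi_f(X)B_K,$$
and
$$\Lambda(X)=\bar X\oplus\Lambda_0(X)\oplus\dots\oplus\Lambda_{N-1}(X).$$

This map is positive. Since $\phi_f(I)\le2$, the bound (8) gives $\Lambda(I)\preceq I$. For PSD $X$, the bounds (4) and $\operatorname{tr}B_K\le2R/\lambda$ give
$$\operatorname{tr}\Lambda(X)\le\frac{1+2/\pi_*}{k}\operatorname{tr}X.$$
For large $k$, Lemma 5 thus applies with $9\eta$ in place of $\eta$. Fix an outcome with
$$\|\Lambda(A-\mathbb EA)\|\le81\eta^2,\qquad\Lambda(A^2-A)\preceq567\eta^2I.$$

Put $\Gamma=2A-A^2$, with diagonal blocks $\Gamma_i$. Then
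$$\Lambda(\mathbb EA-\Gamma)\preceq C_1\eta^2I.\tag{12}$$
The first block of $\Lambda$ also gives $\bar A\preceq10\eta I$ and $\overline{A^2}\preceq11\eta I$. Hence, for every test plane,
$$|\phi_f(\Gamma)|\le40\eta.\tag{13}$$

### Maintaining the first invariant

Primes denote values after the round. The increment $S_i'-S_i$ is the projection onto the image of $A_i$. Since $2x-x^2$ is at most 1 and vanishes at zero,
$$S_i'-S_i\succeq\Gamma_i.\tag{14}$$
By (11), (12) and (14),
$$\bar P'\preceq(1-\eta)\bar P+C_1\eta^2I\preceq(\sigma_{t+1}+C_1\eta)I.$$
This is (9) at time $t+1$.

### Maintaining the second invariant

For $2\times2$ matrices $S$ and $\Delta$, with $\Delta$ PSD,
$$\det(S+\Delta)\ge\det S+\operatorname{tr}(\operatorname{adj}(S)\Delta).$$
Apply this with $\Delta=(S_i'-S_i)|f$ and then use (14). We obtain $h_f'\ge h_f+\phi_f(\Gamma)$.

The target $\tau_t^2$ increases by
$$g=\tau_{t+1}^2-\tau_t^2=2\eta\sigma_t\tau_t+\eta^2\sigma_t^2\le2\eta.$$
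Thus $z_f'\le(z_f+g-\phi_f(\Gamma))^+$, and (13) gives
$$z_f'^2\le z_f^2+2z_f\big(g-\phi_f(\Gamma)\big)+(42\eta)^2.\tag{15}$$

The adjugate satisfies $\operatorname{tr}(M_{f,i}P_i)=\operatorname{tr}(S_i|f)-2\det(S_i|f)$. If $z_f>0$, then $h_f<\tau_t^2$. In that case, (9) and (11) yield
$$\begin{aligned}\phi_f(\mathbb EA)&\ge\eta\big(\operatorname{tr}(\bar S|f)-2h_f\big)\\&\ge2\eta(\tau_t-C_1\eta-\tau_t^2)\ge g-(2C_1+1)\eta^2.\end{aligned}$$
Substituting in (15), we get, whether or not $z_f>0$,
$$z_f'^2\le z_f^2+2z_f\,\phi_f(\mathbb EA-\Gamma)+C_2\eta^2.$$
Multiply by $B_K/\pi_s$ and sum over the test planes of the patches in $\mathcal K_s$. By (8) and (12),
$$Z_s'\preceq Z_s+28R\,\Lambda_s(\mathbb EA-\Gamma)+7RC_2\eta^2I\preceq Z_s+C_3\eta^2I.$$
This is (10) at time $t+1$.

### Finishing

After $N$ rounds, $\sigma_N\le\varepsilon$, so (9) gives $\sum_iP_i\preceq2\varepsilon kI$. Apply Lemma 9 to the unused batch $\mathcal K_N$, with $\rho=(1-2\varepsilon)\pi_N$. Its hypothesis holds for large $k$, since
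$$\frac{\rho\lambda}3=\frac83(1-2\varepsilon)\varepsilon k\ge2.4\,\varepsilon k.$$

Give the resulting turns $J_i$ colour $i$, using valid colourings of the patches in $\mathcal K_N$. Leave all unused patches uncoloured. By Lemma 8, the colourings extend to $k$ disjoint closed edge sets in $G$. The $i$th contains the spanning set of turns $F_i\cup J_i$, and hence contains a $T$-tree.

Every lower bound required of $k$ depended only on $\gamma$. This proves Theorem 1. ∎
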